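\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\hh}{\hat{h}}
\newcommand{\hst}{h_{\mathrm{st}}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\trop}{\mathrm{trop}}
\newcommand{\tors}{\mathrm{tors}}

\begin{document}

\title[Ramification and the Lang--Silverman conjecture]{Arakelov--Green's functions, ramification, and the Lang--Silverman conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a lower bound for the canonical height of a point $P$ generating a Zariski dense subgroup of an abelian variety $A$ over a number field of degree $D$. It has the form
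\[\hh(P)\ge \frac{c\,h(A/K)}{(D\sigma)^{\kappa}},\]
where $h(A/K)$ is the Faltings height, $c$ and $\kappa$ depend only on $\dim A$, and $\sigma$ is a Szpiro ratio whose denominator counts both the primes of bad reduction and the primes ramified in the field of moduli. There is no hypothesis on the reduction or the polarization. It follows that the generalized Szpiro conjecture implies the Lang--Silverman conjecture for all abelian varieties over number fields. The form of Szpiro's conjecture that is uniform in the field gives a Lang--Silverman constant that depends only on $\dim A$ and, polynomially, on $D$.
\end{abstract}

\maketitle

\section{Introduction}

A set of rational points of small canonical height has to be well distributed at every place, while the arithmetic of the ground field tends to prevent this. Hindry and Silverman \cite{HS} exploited this tension, through Elkies' lower bound for averages of Green's functions, to show that Szpiro's conjecture implies Lang's conjecture on the smallest positive height on an elliptic curve. Looper \cite{Looper} extended the Green's functions of Baker and Rumely \cite{BR} to arbitrary dimension and obtained from them a Lehmer-type bound on a fixed abelian variety. In this paper we use her functions to bound heights when the abelian variety and the number field both vary.

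Let $A$ be an abelian variety of dimension $g\ge1$ over a number field $K$ of degree $D$. Write $\Delta_K$ for the absolute value of the discriminant of $K$ and $N_{A/K}$ for the norm of the conductor of $A$. Put $h(A/K)=\max\{1,h_F(A/K)\}$, where $h_F(A/K)$ is the Faltings height of the N\'eron model over $K$, divided by $D$ as usual. It is at least the stable height $\hst(A)$. We say that $P\in A(K)$ \emph{generates} $A$ if $\Z P$ is Zariski dense. The Lang--Silverman conjecture \cite{Silverman} predicts that
\begin{equation}\label{LS}
\hh_{\mathcal L}(P)\ge c(g,K)\,h(A/K)
\end{equation}
for every generating point $P$ and every symmetric ample $\mathcal L$, with $c(g,K)>0$.

If $P$ generates $A$, then the triple formed by $A$, the polarization $\phi_{\mathcal L}$, and $P$ has no nontrivial automorphisms. It therefore has a unique model $(A_0,\lambda_0,P_0)$ over its field of moduli $K_0\subseteq K$. We define
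\begin{equation}\label{sigma}
\rr=1+\sum_{p\,\mid\, N_{A_0/K_0}\Delta_{K_0}}\log p,
\qquad
\sigma=\max\Big\{1,\frac{h(A/K)}{\rr}\Big\}.
\end{equation}
Every prime dividing $N_{A/K}$ occurs in this sum. Our main inequality is unconditional.

\begin{thm}[cf.~\S\ref{sec:LS}]\label{thmA}
For each $g\ge1$ there are constants $c=c(g)>0$ and $\kappa=\kappa(g)$ with the following property. Let $A$ be an abelian variety of dimension $g$ over a number field $K$ of degree $D$, let $\mathcal L$ be a symmetric ample line bundle on $A$, and let $P\in A(K)$ generate $A$. Then
\[\hh_{\mathcal L}(P)\ge\frac{c\,h(A/K)}{(D\sigma)^{\kappa}}.\]
\end{thm}

The generalized Szpiro conjecture \cite[Conjecture 3.4]{Hindry} asserts that
\begin{equation}\label{Sz}
h(A/K)\le C(g,K)\,(1+\log N_{A/K}).
\end{equation}
When $K$ varies, the discriminant has to be included. The expected inequality is
\begin{equation}\label{USz}
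h(A/K)\le \Phi(D)\,\big(1+\log (N_{A/K}\Delta_K)\big),
\end{equation}
where $\Phi\ge1$ is a nondecreasing function depending only on $g$. By restriction of scalars, \eqref{Sz} over $\Q$ in all dimensions gives \eqref{USz} for some $\Phi$. The uniform form of the conjecture, which is the analogue of the uniform $abc$ conjecture, allows $\Phi$ to be constant.

\begin{thm}[cf.~\S\ref{sec:LS}]\label{thmB}
Fix $g\ge1$.
\begin{enumerate}
\item[(a)] Fix $K$. If \eqref{Sz} holds for all abelian varieties of dimension $g$ over $K$, then so does \eqref{LS}.
\item[(b)] If \eqref{USz} holds in dimension $g$ over all number fields, then for all $K,A,\mathcal L,P$ as in Theorem \ref{thmA},
\[\hh_{\mathcal L}(P)\ge\frac{c'\,h(A/K)}{(D^3\Phi(D))^{\kappa}},\qquad c'=c'(g)>0.\]
\end{enumerate}
\end{thm}

For $\Phi$ of polynomial growth, part (b) is at once a Lang--Silverman bound and a Lehmer-type bound. The method also applies to torsion.

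\begin{cor}[cf.~\S\ref{sec:LS}]\label{corC}
Suppose that \eqref{USz} holds in each dimension with $\Phi$ of polynomial growth. Then $\#A(K)_{\tors}\le C(g)D^{C(g)}$ for all $A$ and $K$.
\end{cor}

For $g=1$, Theorem \ref{thmB}(a) is the theorem of Hindry and Silverman. Petsche \cite{Petsche} gave a version polynomial in $D$ and in the usual Szpiro ratio. That ratio omits the discriminant, so \eqref{USz} does not bound it in terms of $D$, and Theorem \ref{thmB}(b) appears to be new even for elliptic curves. In higher dimension, Masser \cite{Masser} and David \cite{David} obtained the first bounds uniform in $A$, and Looper and Yap \cite{LY} proved the Lang--Silverman conjecture over function fields of characteristic $0$.

The closest earlier work is that of Gao and Gu \cite{GG}. They prove \eqref{LS} and the uniform boundedness of torsion for \emph{semistable} abelian varieties over a fixed number field, assuming a weakened form of \eqref{Sz} in dimensions up to $8g$. They treat unstable reduction over function fields. They also observe that removing semistability over number fields would give a constant depending only on $g$ and $D$, by restriction of scalars. That argument would call on Szpiro's conjecture in dimensions growing with $D$. Theorem \ref{thmB} removes semistability, uses Szpiro's conjecture in dimension $g$ alone, and gives polynomial dependence on $D$.

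We do not prove \eqref{LS} unconditionally. Our exponent $\kappa$ is $O(g^3)$ and has not been optimized. It is larger than those in \cite{Petsche,GG} in the cases that they cover, and far from what Lehmer's conjecture predicts for a fixed $A$.

The proof follows the outline of \cite{HS,Looper,LY}. A theorem of Bost bounds the sum over all places of the $n$th Green's function, evaluated at points of small height, by roughly $h(A/K)/n$. We then show that the primes in \eqref{sigma} contribute positive amounts that do not decay with $n$. At a place of positive toric rank, this comes from averaging a determinant over the theta group. The other primes are treated together, whether they arise from unstable reduction or from ramification in $K_0$. If $\tau$ lies in an inertia group of $\Qb/\Q$ at such a prime, then $A$ and its conjugate $A^\tau$ have the same reduction, and $(P,\tau P)$ reduces to the diagonal. Over the field of moduli, $\tau$ can be chosen so that this congruence does not lift to characteristic $0$. It then forces the determinant to be highly divisible. The use of unstable reduction to confine rational points to a proper subscheme is due, over function fields, to \cite{GG}. The principle that ramification raises heights goes back to \cite{Silverman}.

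\section{Definitions and background}

All number fields lie in a fixed $\Qb$. The absolute value $|\cdot|_v$ at a place $v$ of a number field $F$ extends the usual one on $\Q$, and $n_v=[F_v:\Q_v]/[F:\Q]$. If $v\mid p$ has uniformizer $\varpi_v$, then
\begin{equation}\label{weight}
n_v\log|\varpi_v|_v^{-1}=\frac{\log Nv}{[F:\Q]}\ge\frac{\log p}{[F:\Q]}.
\end{equation}
From now on, the constants $C$ and those implied by $\ll$, $\gg$ and $O(\cdot)$ depend only on a bound for the dimensions involved.

For a principally polarized abelian variety $(W,\lambda)$, let $L$ be the pullback of the Poincar\'e bundle by $(1,\lambda)$. Then $L\cong M^2$ for any symmetric line bundle $M$ defining $\lambda$ over an algebraic closure, and $L^2$ is very ample. Degrees and canonical heights $\hh$ on $W$ and its subvarieties are taken with respect to $L$, and $\deg 0=1$. Products carry the product polarization. If $W$ is defined over $F$, then $W$ is semistable over $F(W[12])$ by Raynaud's criterion. All its endomorphisms, and hence all its abelian subvarieties, are defined over $F(W[3])$ by \cite{Silverberg}.

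\subsection{Arakelov--Green's functions}

Let $(W,\lambda)$ be principally polarized over $F$, and let $H\ne0$ be an abelian subvariety defined over $F$. For $n\ge1$ put
\[V_n=H^0(H,L^n),\qquad c(n)=\dim V_n=\frac{n^{\dim H}\deg H}{(\dim H)!}.\]
The rigidified bundle $L$ has a canonical metric at each place $v$. We give $V_n\otimes\C_v$ the supremum norm if $v$ is nonarchimedean, and the $L^2$-norm for the Haar probability measure if $v$ is archimedean.

\begin{definition}\label{def:g}
Let $s_1,\dots,s_{c(n)}$ be an orthonormal basis of $V_n\otimes\C_v$. For $\vec P=(P_1,\dots,P_{c(n)})\in H(\C_v)^{c(n)}$, set
\[g_{n,v}(\vec P)=-\frac{1}{n\,c(n)}\log\big\|\det\big(s_j(P_i)\big)\big\|_v.\]
We call $\vec P$ \emph{unisolvent} if the determinant is nonzero.
\end{definition}

Up to an additive constant, this is the function introduced in \cite[\S2]{Looper}. It is independent of the orthonormal basis, and $g_{n,v}\ge0$ for nonarchimedean $v$. A set of points that lies on no divisor in $|L^n|$ contains a unisolvent tuple.

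We use three standard results. First, Bost \cite[Theorem 4.10]{Bost}, building on work of Moret-Bailly, shows that over a finite extension of $F$ the norms above come from a hermitian vector bundle of normalized slope
\[-\tfrac12\hst(H)+\tfrac14\log c(n)+O(1).\]
(His lattice of sections does not depend on the Moret-Bailly model, and every algebraic point extends to a section of some such model. Its local norms are therefore the supremum norms.) For unisolvent $\vec P\in H(F)^{c(n)}$, the product formula gives
\begin{equation}\label{bost}
\sum_v n_v\,g_{n,v}(\vec P)\le\frac{1}{c(n)}\sum_i\hh(P_i)+\frac{\hst(H)+C}{2n}.
\end{equation}

Second, if $H^\perp$ is the complement of $H$ for $\lambda$, then the isogeny $H\times H^\perp\to W$ has degree at most $(\deg H)^2$. Faltings' isogeny inequality and Bost's bound $\hst(H^\perp)\ge-C$ (see \cite{GR}) give
\begin{equation}\label{sub}
\hst(H)\le\hst(W)+\log\deg H+C.
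\end{equation}

Third, for archimedean $v$, give $W(\C_v)$ the flat metric defined by the Riemann form of $L$. Let $\rho_v$ be the minimum of $1$ and the length of a shortest nonzero period. Masser's matrix lemma, in the form of \cite{Autissier}, states that
\begin{equation}\label{matrix}
\sum_{v\mid\infty}n_v\,\rho_v^{-2}\ll\max\{1,\hst(W)\}.
\end{equation}

\subsection{Places of positive toric rank}\label{sec:trop}

Suppose that $W$ is semistable over $F$ and has bad reduction at $v$. After an unramified extension of $F_v$, Raynaud's uniformization provides a lattice $Y\ne0$ with a positive definite integral form $\langle\cdot,\cdot\rangle$, the monodromy pairing, and a homomorphism $\trop:W(\C_v)\to Y_\R/Y$. If $Y^\vee$ denotes the dual lattice, then
\[\trop(W(F_v))\subseteq Y^\vee/Y,\qquad \trop(W[m])=\tfrac1mY/Y.\]
Let $\theta$ be a section of $M$ over $\C_v$ with supremum norm $1$. There is a $\xi\in Y_\R$ such that, for all $x\in W(\C_v)$,
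\begin{equation}\label{theta}
-\log\|\theta(x)\|_v\ge\tfrac12\,\mathrm{dist}\big(\trop(x)+\xi,\,Y\big)^2\,\log|\varpi_v|_v^{-1}.
\end{equation}
Indeed, the right side is the value of $-\log\|\theta\|_v$ at the point of the skeleton above $\trop(x)$, and that point is the Shilov boundary of its fibre; see \cite{FRSS,dJS}.

Let $I_v$ be the mean of $\langle y,y\rangle$ over the Voronoi cell of $Y$. The formula of de Jong and Shokrieh \cite[Theorem A]{dJS} expresses $\hst(W)$ as $[F:\Q]^{-1}\sum_v I_v\log Nv$, plus nonnegative terms, minus a constant. Put
\[\ell_v=\min_{0\ne y\in Y}\langle y,y\rangle.\]
The Voronoi cell is convex and contains the ball of radius $\sqrt{\ell_v}/2$ about $0$. Integrating along rays gives $I_v\ge\ell_v/12$. Hence
\begin{equation}\label{moment}
\sum_{v\text{ bad}}\ell_v\log Nv\ll[F:\Q]\max\{1,\hst(W)\}.
\end{equation}

\subsection{Dense subgroups}

Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Philippon} provides a constant $c_0\ge1$, depending only on a bound for the dimension, with the following property. Let $S\subset H(\Qb)$ be finite with $0\in S$. If the $(\dim H)$-fold sum $S+\dots+S$ lies on a divisor in $|L^n|$, then some abelian subvariety $B\subsetneq H$ satisfies
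\begin{equation}\label{zero}
\#\big((S+B)/B\big)\deg B\le(c_0n)^{\dim H-\dim B}\deg H.
\end{equation}
We apply it to an extremal subgroup, a device due to Philippon and Waldschmidt \cite{PW}.

\begin{definition}
Let $\Gamma\subset W(\Qb)$ be a finitely generated group, and let $\mu\ge1$. For an abelian subvariety $B\subseteq W$, put
\[\delta_\mu(B)=[\Gamma:\Gamma\cap B]\,\deg(B)\,\mu^{\dim B}\in[1,\infty].\]
We say that $\Gamma$ is \emph{$\mu$-dense} if $\delta_\mu(B)\ge\delta_\mu(W)$ for all $B$.
\end{definition}

The function $\delta_\mu$ attains its minimum, since it takes finitely many values below $\delta_\mu(W)$. A $\mu$-dense group is $\mu'$-dense for $1\le\mu'\le\mu$, and a Zariski dense group is $\mu$-dense for all $\mu$.

\begin{lem}\label{lem:dense}
Let $\Gamma$ be generated by finitely many points of height at most $\epsilon$, and suppose that $H\neq0$ minimizes $\delta_\mu$. If $c_0n<\mu$, then the points of $\Gamma\cap H$ of height at most $C\delta_\mu(W)^4\epsilon$ lie on no divisor of $H$ in $|L^n|$.
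\end{lem}

\begin{proof}
Put $\delta=\delta_\mu(W)$ and $k=[\Gamma:\Gamma\cap H]$, so that $k\deg(H)\mu^{\dim H}\le\delta$. By Schreier's lemma, $\Gamma\cap H$ is generated by words of length at most $2k$ in the given generators. Let $S$ consist of the words of length at most $\delta$ in these new generators. Balls in a Cayley graph grow strictly until they fill the group. Thus for every abelian subvariety $B\subsetneq H$,
\[\#\big((S+B)/B\big)\ge\min\{\delta,\,[\Gamma\cap H:\Gamma\cap B]\}.\]
Whichever term is smaller, we obtain
\[\#\big((S+B)/B\big)\deg(B)\,\mu^{\dim B}\ge\deg(H)\,\mu^{\dim H},\]
using $\delta_\mu(B)\ge\delta_\mu(H)$ for the second. So \eqref{zero} fails for every $B$, and the $(\dim H)$-fold sum of $S$ lies on no divisor in $|L^n|$. Its points are words of length at most $2\delta^2\dim H$ in the original generators, which gives the bound on their heights.
\end{proof}

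\begin{lem}\label{lem:ker}
Let $a,b:B\to B'$ be distinct homomorphisms of abelian varieties over an algebraically closed field. Let $N'$ be a symmetric line bundle on $B'$ whose square is very ample. Let $N$ be an ample line bundle on $B$ numerically equivalent to $a^*N'\otimes b^*N'$. Then $\ker(a-b)$ lies on a divisor in $|N^5|$.
\end{lem}

\begin{proof}
Choose a section of $(N')^2$ that vanishes at $0$ but not on all of the image of $a-b$, and pull it back to $B$. By the parallelogram law, $N^5\otimes(a-b)^*(N')^{-2}$ is numerically equivalent to $N\otimes(a+b)^*(N')^2$. It is therefore ample, and so has a nonzero section. The product of these two sections defines the required divisor.
\end{proof}

\subsection{Fields of moduli}\label{sec:moduli}

Consider a tuple $(A,\lambda,P_1,\dots,P_r)$ over $K$, consisting of a polarized abelian variety and marked points. Call it \emph{rigid} if it has no nontrivial automorphism over $\Qb$. Its \emph{field of moduli} $K_0\subseteq K$ is the fixed field of the group of those $\tau\in\mathrm{Gal}(\Qb/\Q)$ for which the tuple is isomorphic to $(A^\tau,\lambda^\tau,\tau P_1,\dots,\tau P_r)$.

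For a rigid tuple these isomorphisms are unique, so they satisfy Weil's cocycle condition. The tuple therefore has a unique model over $K_0$, whose base change to $K$ is the given tuple. We call a tuple \emph{minimal over $K$} if it is rigid and $K_0=K$.

\section{Lower bounds for Green's functions}

Throughout this section, $H\subseteq W$ and $F$ are as in Definition \ref{def:g}, and $\vec P\in H(F)^{c(n)}$ is unisolvent. We abbreviate $c=c(n)$ and $b=\dim H$.

\subsection{An Elkies-type bound that is uniform in the abelian variety}

\begin{lem}\label{lem:arch}
Let $v$ be archimedean, and put $\beta_v=\log(2n\deg(H)/\rho_v)$.
\begin{enumerate}
\item[(a)] We have $g_{n,v}(\vec P)\ge-C\beta_v/n$.
\item[(b)] If $H=W$ and all the $P_i$ lie within distance $e^{-4}$ of a single point of $W(\C_v)$, then $g_{n,v}(\vec P)\ge1-C\beta_v/n$.
\end{enumerate}
\end{lem}

\begin{proof}
For $s\in V_n\otimes\C_v$ and $x\in H(\C_v)$, we can write
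\[\|s(x+z)\|=|f_x(z)|\,e^{-\pi n|z|^2/2}\]
with $f_x$ entire on the Lie algebra of $H$. The open ball of radius $\rho_v/(2\sqrt n)$ embeds in $H(\C_v)$, whose volume is $\deg(H)/b!$. The sub-mean value inequality on this ball gives $\|s\|_{\sup}\le e^{C\beta_v}\|s\|_{L^2}$. By Hadamard's inequality,
\[\|\det(s_j(P_i))\|\le c^{c/2}\prod_j\max_i\|s_j(P_i)\|.\]
Since $\log c\ll\beta_v$, this proves (a).

In (b) we have $c=(2n)^b$. Vanishing to order at least $n$ at the given point $x$ imposes at most $n^b\le c/2$ linear conditions. Choose an orthonormal basis in which at least $c/2$ sections $s$ satisfy them. The Schwarz lemma for $f_x$ on the unit ball gives
\[\|s(P_i)\|\le e^{-4n}e^{\pi n/2}\|s\|_{\sup}\le e^{-2n}\|s\|_{\sup}.\]
This improves the bound for the determinant by a factor $e^{-nc}$.
\end{proof}

\begin{prop}\label{prop:global}
Let $h\ge\max\{1,\hst(W)\}$. For any finite set $T$ of nonarchimedean places of $F$,
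\[\max_i\hh(P_i)\ge\sum_{v\in T}n_v\,g_{n,v}(\vec P)-\frac{C\,\big(h+\log(2n\deg H)\big)}{n}.\]
If the hypothesis of Lemma \ref{lem:arch}(b) holds at an archimedean place $v$, then the sum over $T$ may be replaced by $n_v$.
\end{prop}

\begin{proof}
Combine \eqref{bost}, \eqref{sub}, Lemma \ref{lem:arch}, and the nonnegativity of $g_{n,v}$ at nonarchimedean places. By \eqref{matrix}, we have $\sum_{v\mid\infty}n_v\log(1/\rho_v)\ll h$.
\end{proof}

\subsection{Positivity at nonarchimedean places}

\begin{lem}\label{lem:toric}
Suppose that $H=W$ is semistable over $F$ and has bad reduction at $v\nmid2$. If $n\ge\ell_v$ is a power of $2$, then
\[g_{n,v}(\vec P)\ge\frac{1}{20\,\ell_v}\log|\varpi_v|_v^{-1}.\]
\end{lem}

\begin{proof}
We work over $\C_v$. Lift each $\zeta\in W[2n]$ to an element of finite order in the theta group of $L^n$. This element preserves the canonical metric, so it acts on $V_n$ by an isometry $u_\zeta$ with
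\[\|(u_\zeta s)(x)\|=\|s(x+\zeta)\|.\]
We have $|\det u_\zeta|=1$, and $u_{\zeta+\zeta'}$ differs from $u_\zeta u_{\zeta'}$ by a scalar of absolute value $1$. The theta group acts irreducibly \cite{Mumford}, and $\#W[2n]=c^2$. Schur's lemma therefore gives
\[\sum_\zeta u_\zeta E\,u_\zeta^{-1}=c\,\mathrm{tr}(E)\cdot\mathrm{id}\qquad\text{for all }E\in\mathrm{End}(V_n).\]

Let $s=\theta^{2n}$, which has norm $1$, and choose a linear form $\varphi$ of norm $1$ with $\varphi(s)=1$. Taking $E=\varphi(\cdot)s$, we find that
\[f=c^{-1}\sum_\zeta\varphi(u_\zeta^{-1}f)\,u_\zeta s\qquad\text{for all }f\in V_n.\]
As $c$ is a power of $2$, the sections $u_\zeta s$ generate the unit ball of $V_n$. By multilinearity, there are $\zeta_1,\dots,\zeta_c\in W[2n]$ such that
\[-nc\,g_{n,v}(\vec P)\le\log\big\|\det\big((u_{\zeta_j}s)(P_i)\big)\big\|.\]
The right side is unchanged when all the $\zeta_j$ are translated by the same $\zeta\in W[2n]$, because $|\det u_\zeta|=1$. Apply the ultrametric inequality after each such translation, and average over $\zeta$. This yields
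\begin{equation}\label{avg}
g_{n,v}(\vec P)\ge\frac{2}{c^2}\sum_{\zeta\in W[2n]}\min_i\big(-\log\|\theta(P_i+\zeta)\|\big).
\end{equation}

Choose $y\in Y$ with $\langle y,y\rangle=\ell_v$, and put $\chi(x)=\langle\trop(x),y\rangle\in\R/\Z$. The character $\chi$ vanishes at every $P_i$. It is nontrivial on $W[2n]$, where it takes the value $\ell_v/2n$. By the Cauchy--Schwarz inequality,
\[\mathrm{dist}\big(\trop(P_i+\zeta)+\xi,\,Y\big)^2\ge\frac{\sin^2\big(\pi(\chi(\zeta)+\langle\xi,y\rangle)\big)}{\pi^2\ell_v}.\]
The numerator has mean $1/2$ over $W[2n]$. Since $2\pi^2<20$, the lemma follows from \eqref{theta} and \eqref{avg}.
\end{proof}

We use a bar to denote reduction, over the algebraic closure of the residue field.

\begin{lem}\label{lem:good}
Suppose that $H$ has good reduction at $v$ and that all the $\overline{P}_i$ lie on one divisor of $\overline H$ in $|\overline L{}^{5}|$. If $n\ge10$, then
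\[g_{n,v}(\vec P)\ge\frac{1}{20\cdot2^{b}}\log|\varpi_v|_v^{-1}.\]
\end{lem}

\begin{proof}
Let $\mathcal H$ be the abelian scheme extending $H$ over the integers of the completed maximal unramified extension of $F_v$. For $m\ge1$, the module $\Lambda_m=H^0(\mathcal H,L^m)$ is the unit ball for the supremum norm, and its formation commutes with reduction. Lift an equation of the divisor to $s\in\Lambda_5$. Then $\|s(P_i)\|\le|\varpi_v|$ for all $i$.

Put $a=\lfloor n/10\rfloor\ge n/20$. Multiplication by $\overline s^{\,a}$ is injective, so $s^a\Lambda_{n-5a}$ is a direct summand of $\Lambda_n$. Its rank is at least $2^{-b}c$. In a basis of $\Lambda_n$ adapted to this summand, at least $2^{-b}c$ columns of the evaluation matrix are divisible by $\varpi_v^a$.
\end{proof}

\section{Small points over the field of moduli}

In this section $(Z,\lambda)$ is a principally polarized abelian variety of dimension $g\ge1$, and $(Z,\lambda,P_1,\dots,P_r)$ is minimal over $K$. Let $\Gamma$ be the group generated by the $P_i$. Let $\Sigma$ be the set of primes dividing $N_{Z/K}\Delta_K$, and put $\rr=1+\sum_{p\in\Sigma}\log p$. For $\tau\in\mathrm{Gal}(\Qb/\Q)$, put
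\[W_\tau=Z\times Z^\tau,\qquad\Gamma_\tau=\{(P,\tau P):P\in\Gamma\}.\]
Both depend only on $\tau|_K$. The following lemma is the only place where minimality is used.

\begin{lem}\label{lem:inertia}
Let $p\in\Sigma$ be odd, and suppose that $Z$ has potentially good reduction at every prime of $K$ above $p$. Then there are a prime $\mathfrak P\mid p$ of $\Qb$ and an element $\tau\in\mathrm{Gal}(\Qb/\Q)$ with the following property. Let $H\subseteq W_\tau$ be any abelian subvariety that projects onto $Z$ and satisfies
\[[\Gamma_\tau:\Gamma_\tau\cap H]\,\deg H<p.\]
Then the reduction of $\Gamma_\tau\cap H$ at $\mathfrak P$ lies on a divisor of $\overline H$ in $|\overline L{}^{5}|$.
\end{lem}

\begin{proof}
Choose a prime $\mathfrak p\mid p$ of $K$ that is either ramified over $\Q$ or bad for $Z$. Choose $\mathfrak P\mid\mathfrak p$, and let $I\subset\mathrm{Gal}(\Qb/\Q)$ be its inertia group. If $\mathfrak p$ is ramified, take $\tau\in I$ with $\tau|_K\ne\mathrm{id}$. Otherwise $I$ fixes $K$, and by the N\'eron--Ogg--Shafarevich criterion we can take $\tau\in I$ that moves a point of $Z$ of $2$-power order.

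Let $\mathcal Z$ be the abelian scheme extending $Z$ over the valuation ring of $\mathfrak P$. Its base change along $\tau$ extends $Z^\tau$. Since $\tau$ acts trivially on the residue field, we obtain an isomorphism of polarized abelian varieties
\[\iota:\overline Z\to\overline{Z^\tau},\qquad\iota(\overline x)=\overline{\tau x}\quad\text{for all }x\in Z(\Qb).\]
Reduction is injective on torsion of order prime to $p$. Our choice of $\tau$ therefore ensures that
\begin{equation}\label{choice}
\tau|_K\ne\mathrm{id}\qquad\text{or}\qquad\iota\ne\mathrm{id}.
\end{equation}

Let $p_1:H\to Z$ and $p_2:H\to Z^\tau$ be the projections. The homomorphisms $\iota\overline p_1$ and $\overline p_2$ agree on the reduction of $\Gamma_\tau\cap H$. By Lemma \ref{lem:ker}, it is enough to show that they are distinct.

Suppose that $\iota\overline p_1=\overline p_2$. If $x\in\ker p_1$ is torsion of order prime to $p$, then $p_2(x)$ reduces to $0$, so $p_2(x)=0$ and $x=0$. Hence $\ker p_1$ is a finite $p$-group. Its order is at most $\deg H<p$, so $p_1$ is an isomorphism. The homomorphism $\phi=p_2p_1^{-1}$ reduces to $\iota$. Since reduction is injective on homomorphisms, $\phi$ respects the principal polarizations, and in particular it is an isomorphism.

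For each $i$, the point $\tau P_i-\phi(P_i)$ is killed by the integer $[\Gamma_\tau:\Gamma_\tau\cap H]<p$, and it reduces to $0$. So $\phi(P_i)=\tau P_i$. Minimality now forces $\tau|_K=\mathrm{id}$ and $\phi=\mathrm{id}$, contradicting \eqref{choice}.
\end{proof}

\begin{thm}\label{thm:main}
There is an $X_0=X_0(g)$ with the following property. Let $h\ge\max\{1,\hst(Z)\}$ and $X\ge X_0$ be real numbers such that
\[[K:\Q]\le X\qquad\text{and}\qquad h\le X\rr.\]
Put $\kappa_0=200g^3$. If $\Gamma$ is $X^{\kappa_0}$-dense, then $\max_i\hh(P_i)\ge hX^{-\kappa_0}$.
\end{thm}

\begin{proof}
Throughout, $X$ is assumed large in terms of $g$. Put $\epsilon=\max_i\hh(P_i)$, $Q=X^{15g}$ and $K'=K(Z[12])$. Then $[K':\Q]\ll X$, and $Z$ is semistable over $K'$. Divide $\Sigma$ into three parts:
\begin{itemize}
\item $\Sigma_0$ consists of the primes $p\le Q$;
\item $\Sigma_1$ consists of the primes $p>Q$ lying below a bad place of $Z_{K'}$;
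\item $\Sigma_2$ consists of the remaining primes.
\end{itemize}
Write $\rr_j=\sum_{p\in\Sigma_j}\log p$. One of the numbers $\rr_1$, $\rr_2$ and $1+\rr_0$ is at least $h/3X$. In the first two cases we take $\mu=X^7$ and let $n$ be the power of $2$ with $X^6\le n<2X^6$, so that $c_0n<\mu$.

\medskip
\noindent\textbf{Case 1}: $\rr_1\ge h/3X$. Take $H=W=Z$ and $F=K'$. For each $p\in\Sigma_1$, choose a bad place $v(p)\mid p$. By \eqref{moment},
\[\sum_{p\in\Sigma_1}\ell_{v(p)}\log p\ll Xh.\]
The primes with $\ell_{v(p)}>X^3$ thus contribute $O(h/X^2)$ to $\rr_1$, and the others contribute at least $h/6X$. Let $T$ be the set of places $v(p)$ with $\ell_{v(p)}\le X^3$.

Since $\Gamma$ is $\mu$-dense, Lemma \ref{lem:dense} gives a unisolvent tuple $\vec R$ of points of $\Gamma$ of height $\ll X^{28g}\epsilon$. By Lemma \ref{lem:toric} and \eqref{weight},
\[\sum_{v\in T}n_v\,g_{n,v}(\vec R)\gg\frac{h}{X^5}.\]
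The error term in Proposition \ref{prop:global} is $O(hX^{-6}\log X)$. Hence $\epsilon\gg hX^{-28g-5}$.

\medskip
\noindent\textbf{Case 2}: $\rr_2\ge h/3X$. Lemma \ref{lem:inertia} attaches to each $p\in\Sigma_2$ a pair $(\mathfrak P_p,\tau_p)$. There are at most $X$ possibilities for $\tau_p|_K$. So there are a $\tau$ and a set $\Sigma'\subseteq\Sigma_2$ such that
\[\tau_p|_K=\tau|_K\ \text{ for all }p\in\Sigma',\qquad\sum_{p\in\Sigma'}\log p\ge\frac{h}{3X^2}.\]
Take $W=W_\tau$ and $F=K'\cdot\tau(K')$. Then $[F:\Q]\ll X^2$ and $\hst(W)\le2h$. Every abelian subvariety of $W$ is defined over $F$ and has good reduction above $\Sigma'$.

Let $H\subseteq W$ minimize $\delta_\mu$ for the group $\Gamma_\tau$. Then
\begin{equation}\label{small}
[\Gamma_\tau:\Gamma_\tau\cap H]\,\deg H\le\delta_\mu(W)=2^{2g}(2g)!\,X^{14g}\le Q.
\end{equation}
Let $B$ be the image of $H$ in $Z$. We have $[\Gamma:\Gamma\cap B]\le[\Gamma_\tau:\Gamma_\tau\cap H]$. We also have $\deg B\le\deg H$, because the polarization of $W$ exceeds the pullback of that of $Z$ by a nef class. So $[\Gamma:\Gamma\cap B]\deg B\le Q$. If $B\ne Z$, the density hypothesis would make this product at least $X^{\kappa_0}>Q$. Thus $H$ projects onto $Z$.

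The generators of $\Gamma_\tau$ have height at most $2\epsilon$. By Lemma \ref{lem:dense}, there is a tuple $\vec R$ in $\Gamma_\tau\cap H$ that is unisolvent on $H$ and whose points have height $\ll Q^4\epsilon$. Let $T$ be the set of places of $F$ below the $\mathfrak P_p$ for $p\in\Sigma'$. These primes $p$ exceed $Q$, so by \eqref{small} and Lemma \ref{lem:inertia}, the hypothesis of Lemma \ref{lem:good} holds at every $v\in T$. Together with \eqref{weight}, this gives
\[\sum_{v\in T}n_v\,g_{n,v}(\vec R)\gg\frac{h}{X^4}.\]
Since $\deg H\le Q$, the error term in Proposition \ref{prop:global} is again $O(hX^{-6}\log X)$. Hence $\epsilon\gg hX^{-60g-4}$.

\medskip
\noindent\textbf{Case 3}: $1+\rr_0\ge h/3X$. Chebyshev's bound $\rr_0\le2Q$ gives $h\le X^{17g}$. Here we use the archimedean pigeonhole argument of Masser \cite{Masser}. Take $H=W=Z$ and $F=K$. By \eqref{matrix}, some archimedean place $v$ has $\rho_v^{-2}\ll h$. The torus $Z(\C_v)$ has volume $2^g$, so by a packing argument it is covered by
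\[J\ll\rho_v^{-2g}\ll X^{17g^2}\]
balls of radius $e^{-4}$.

Take $n=\lceil X^{20g}\rceil$ and $\mu=X^{40g^2}$. Then $c_0Jn<\mu$, and $\Gamma$ is $\mu$-dense. By Lemma \ref{lem:dense}, there is a set $S\subseteq\Gamma$ of points of height $\ll X^{160g^3}\epsilon$ that lies on no divisor in $|L^{Jn}|$. For at least one of the $J$ balls, the part of $S$ in that ball lies on no divisor in $|L^n|$, and so contains a unisolvent tuple. Apply the last assertion of Proposition \ref{prop:global} to this tuple. The main term is $n_v\ge1/X$, and the error term is $O(X^{-3g})$. Hence
\[\epsilon\gg X^{-160g^3-1}\ge hX^{-160g^3-17g-1}.\]

In each case the exponent of $X^{-1}$ is smaller than $\kappa_0$. The theorem follows for $X_0$ large enough.
\end{proof}

\section{A Lang--Silverman lower bound on the canonical height}\label{sec:LS}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $(A_0,\lambda_0,P_0)$ be the model of $(A,\phi_{\mathcal L},P)$ over its field of moduli $K_0$. By Zarhin's trick \cite[\S16]{Milne}, the variety $Z=A_0^4\times(A_0^\vee)^4$ has a principal polarization $\lambda$ over $K_0$. It is constructed by means of an isogeny
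\[\pi:A_0^4\times A_0^4\to Z,\qquad\pi(x,y)=(x-\alpha y,\ \lambda_0y),\]
where $\alpha$ is an integer matrix, in such a way that $\pi^*\lambda$ is the product polarization. The varieties $Z$ and $A_0$ have the same bad primes. Moreover $\hst(Z)=8\hst(A)$, since the stable height is invariant under duality by a theorem of Raynaud.

For $1\le i\le8$, let $j_i:A_0\to Z$ be the restriction of $\pi$ to the $i$th factor, and put $P_i=j_i(P_0)$. These points generate a Zariski dense subgroup $\Gamma$ of $Z$, and $\hh(P_i)=2\hh_{\mathcal L}(P)$.

We claim that $(Z,\lambda,P_1,\dots,P_8)$ is minimal over $K_0$. It is rigid because $\Gamma$ is Zariski dense. The map $j_1$ is a closed immersion onto the Zariski closure of $\Z P_1$, and $j_1^*\lambda=\lambda_0$. An isomorphism of the tuple with its conjugate by $\tau$ therefore restricts to an isomorphism of $(A_0,\lambda_0,P_0)$ with its conjugate, and so $\tau$ fixes $K_0$. This proves the claim.

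Apply Theorem \ref{thm:main} in dimension $8g$, with $h=8h(A/K)$ and $X=\max\{X_0(8g),D,8\sigma\}$. The quantity $\rr$ there is the one in \eqref{sigma}. We obtain
\[2\hh_{\mathcal L}(P)\ge8\,h(A/K)\,X^{-200(8g)^3}.\]
Since $X\ll D\sigma$, the theorem follows.
\end{proof}

To use Szpiro's conjecture, we compare conductors and discriminants with their radicals. By \cite{LRS}, the conductor exponent at a prime $\mathfrak p\mid p$ is at most $12g^2\,\mathrm{ord}_{\mathfrak p}(p)$. By Hensel's bound for the different, $\mathrm{ord}_p\Delta_K\le2D^2$. Hence for any $A/K$,
\begin{align}
\log N_{A/K}&\le12g^2D\sum_{p\,\mid\,N_{A/K}}\log p,\label{rad1}\\
\log(N_{A/K}\Delta_K)&\le14g^2D^2\sum_{p\,\mid\,N_{A/K}\Delta_K}\log p.\label{rad2}
\end{align}

\begin{proof}[Proof of Theorem \ref{thmB}]
(a) Every prime dividing $N_{A/K}$ divides $N_{A_0/K_0}$. So \eqref{Sz} and \eqref{rad1} bound $\sigma$ in terms of $g$ and $K$, and Theorem \ref{thmA} gives \eqref{LS}.

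(b) The Faltings height does not increase under extension of the base field. Applying \eqref{USz} and \eqref{rad2} to $A_0/K_0$, we get
\[h(A/K)\le h(A_0/K_0)\le14g^2D^2\Phi(D)\,\rr.\]
Thus $\sigma\le14g^2D^2\Phi(D)$, and we conclude by Theorem \ref{thmA}.
\end{proof}

The same argument describes all the points of small height, whether or not they generate.

\begin{thm}\label{thm:structure}
Assume \eqref{USz} in dimension $g$. Let $(Z,\lambda)$ be a principally polarized abelian variety of dimension $g$ over a number field $K$ of degree $D$. Put $U=(2D\Phi(D))^{C}$, where $C=C(g)$ is sufficiently large. Let $\Gamma$ be the group generated by the points of $Z(K)$ of height at most $h(Z/K)/U$. Then there is an abelian subvariety $B\subsetneq Z_{\Qb}$ with
\[[\Gamma:\Gamma\cap B]\,\deg B\le U.\]
\end{thm}

\begin{proof}
By Northcott's theorem, there are finitely many such points $P_1,\dots,P_r$. Put
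\[X=\max\{X_0,\ 11c_0,\ 14g^2D^2\Phi(D)\},\qquad\mu=X^{\kappa_0},\]
and take $C$ so large that $U\ge\delta_\mu(Z)=2^gg!\,\mu^g$. It is enough to show that $\Gamma$ is not $\mu$-dense.

Suppose that it is. By Lemma \ref{lem:dense}, $\Gamma$ lies on no divisor in $|L^{10}|$. By Lemma \ref{lem:ker} with $N=L^2$, no nontrivial automorphism of $(Z,\lambda)$ fixes $\Gamma$ pointwise. So $(Z,\lambda,P_1,\dots,P_r)$ is rigid, and by \S\ref{sec:moduli} it has a minimal model over a subfield of $K$. Applying \eqref{USz} and \eqref{rad2} to this model gives $h(Z/K)\le X\rr$. Theorem \ref{thm:main} then shows that some $P_i$ has height at least $h(Z/K)/\mu>h(Z/K)/U$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
By Zarhin's trick, it is enough to treat principally polarized varieties. Let $t_g(D)$ be the supremum of $\#Z(K)_{\tors}$ over such varieties of dimension at most $g$ and fields of degree at most $D$. Then $t_0=1$, and we show by induction that $t_g$ has polynomial growth.

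Let $Z$ have dimension $g$, and take $U$ and $B$ from Theorem \ref{thm:structure}. Since $Z(K)_{\tors}\subseteq\Gamma$, we have
\[\#Z(K)_{\tors}\le U\cdot\#\big(Z(K)_{\tors}\cap B\big).\]
Put $e=h^0(B,M)\le U$. The field $K(Z[3e])$ has degree at most $(3U)^{4g^2}D$. Over this field $B$ is defined, and the kernel of its induced polarization, which lies in $B[e]$, consists of rational points. The quotient of $B$ by a maximal isotropic subgroup of this kernel is principally polarized, and the quotient map has degree $e$. Therefore
\[\#Z(K)_{\tors}\le U^2\,t_{g-1}\big((3U)^{4g^2}D\big).\]
Since $U$ is bounded by a polynomial in $D$, this completes the induction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Autissier} P.~Autissier, \emph{Un lemme matriciel effectif pour les vari\'et\'es ab\'eliennes principalement polaris\'ees}, Math. Z. \textbf{273} (2013).

\bibitem{BR} M.~Baker and R.~Rumely, \emph{Equidistribution of small points, rational dynamics, and potential theory}, Ann. Inst. Fourier \textbf{56} (2006).

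\bibitem{Bost} J.-B.~Bost, \emph{Intrinsic heights of stable varieties and abelian varieties}, Duke Math. J. \textbf{82} (1996).

\bibitem{David} S.~David, \emph{Minorations de hauteurs sur les vari\'et\'es ab\'eliennes}, Bull. Soc. Math. France \textbf{121} (1993).

\bibitem{dJS} R.~de Jong and F.~Shokrieh, \emph{Faltings height and N\'eron--Tate height of a theta divisor}, Compos. Math. \textbf{158} (2022).

\bibitem{FRSS} T.~Foster, J.~Rabinoff, F.~Shokrieh and A.~Soto, \emph{Non-Archimedean and tropical theta functions}, Math. Ann. \textbf{372} (2018).

\bibitem{GG} Z.~Gao and K.~Gu, \emph{Uniformity in rational torsion and small points on abelian varieties}, arXiv:2608.22285.

\bibitem{GR} \'E.~Gaudron and G.~R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. \textbf{89} (2014).

\bibitem{Hindry} M.~Hindry, \emph{Why is it difficult to compute the Mordell--Weil group?}, Diophantine Geometry, CRM Series 4, Ed. Norm., Pisa, 2007.

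\bibitem{HS} M.~Hindry and J.~H.~Silverman, \emph{The canonical height and integral points on elliptic curves}, Invent. Math. \textbf{93} (1988).

\bibitem{LRS} P.~Lockhart, M.~Rosen and J.~H.~Silverman, \emph{An upper bound for the conductor of an abelian variety}, J. Algebraic Geom. \textbf{2} (1993).

\bibitem{Looper} N.~R.~Looper, \emph{Arakelov--Green's functions for dynamical systems on projective varieties}, arXiv:2404.06981.

\bibitem{LY} N.~R.~Looper and J.~W.~Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}, arXiv:2603.23396.

\bibitem{Masser} D.~W.~Masser, \emph{Small values of heights on families of abelian varieties}, Diophantine Approximation and Transcendence Theory, Lecture Notes in Math. 1290, Springer, 1987.

\bibitem{Milne} J.~S.~Milne, \emph{Abelian varieties}, Arithmetic Geometry (Storrs, 1984), Springer, 1986.

\bibitem{Mumford} D.~Mumford, \emph{On the equations defining abelian varieties I}, Invent. Math. \textbf{1} (1966).

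\bibitem{Petsche} C.~Petsche, \emph{Small rational points on elliptic curves over number fields}, New York J. Math. \textbf{12} (2006).

\bibitem{Philippon} P.~Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986).

\bibitem{PW} P.~Philippon and M.~Waldschmidt, \emph{Formes lin\'eaires de logarithmes sur les groupes alg\'ebriques commutatifs}, Illinois J. Math. \textbf{32} (1988).

\bibitem{Silverberg} A.~Silverberg, \emph{Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra \textbf{77} (1992).

\bibitem{Silverman} J.~H.~Silverman, \emph{Lower bounds for height functions}, Duke Math. J. \textbf{51} (1984).

\end{thebibliography}

\end{document}
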